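\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,tikz}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cF}{\mathcal F}
\newcommand{\B}{\mathsf B}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\pr}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Arborization of $A_2$ webs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every cluster variable of the Grassmannian $\Gr(3,n)$, and more generally of the Fomin--Pylyavskyy rings of $\mathrm{SL}_3$-invariants, is given by a tree, that is, by a single nested cross product. More precisely, every cluster monomial is the invariant of an $A_2$ basis web which the arborization algorithm turns into a forest. This establishes the forward implication of the tree conjectures of Fomin and Pylyavskyy for all $n$. The main tool is a characterization of arborizable webs. A basis web is arborizable if and only if all its finite covers evaluate to multiples of its powers, and if and only if an explicit network of walls on it admits no closed trajectory.
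\end{abstract}

\tableofcontents

\section{Introduction}

Let $V$ be a complex vector space with a volume form, and $S$ a string of $n$ signs. Attach a vector $v_p\in V$ to each plus sign and a covector $\xi_p\in V^*$ to each minus sign, and let $\cR_S$ be the ring of $\mathrm{SL}(V)$-invariant polynomials in these arguments. By the first fundamental theorem, $\cR_S$ is generated by pairings and determinants. In small dimension it carries two finer structures. One is a basis of planar diagrams. The other is a cluster structure: a distinguished family of generators, the \emph{cluster variables}, grouped into overlapping clusters. A monomial in one cluster and the frozen variables is a \emph{cluster monomial}.

For $\dim V=2$ the two structures agree. The cluster variables are the arcs $\det(v_p,v_q)$, and the cluster monomials are the non-crossing systems of arcs.

For $\dim V=3$ the planar basis consists of Kuperberg's $A_2$ webs \cite{Kup}. Gainutdinov, Jacobsen and Li \cite{GJL} recently showed that these webs form a cellular basis of an analogue of the Temperley--Lieb algebra, a key point being their compatibility with the filtration by the weight of a cut. The cluster structure is due to Scott \cite{Sco} for $S=(+,\dots,+)$, where $\cR_S=\C[\Gr(3,n)]$, and to Fomin and Pylyavskyy \cite{FP} for all $S$ that do not alternate cyclically. Its variables are defined by a recursion involving division, and $\Gr(3,n)$ has infinitely many of them for $n\geq9$. The following description has been expected since 2012.

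\begin{conjecture}[{\cite[Conj.\,10.1 \& 10.6]{FP}}]\label{conj}
The cluster monomials of $\cR_S$ are exactly the invariants of basis webs that are also invariants of forests. The forest is obtained from the web by the arborization algorithm.
\end{conjecture}

\subsection{Main results}

Our first result is the forward implication of Conjecture~\ref{conj}.

\begin{theorem}[Section~\ref{sec:final}]\label{thm:main}
Let $\dim V=3$, and let $S$ be a non-alternating sign string of length $n\geq5$. Every cluster monomial of $\cR_S$ is the invariant of an arborizable basis web. Every cluster variable is the invariant of a tree.
\end{theorem}

Thus every cluster variable of $\Gr(3,n)$ has the same shape as the first non-Pl\"ucker example,
\[
\det(v_1\wedge v_2,\ v_3\wedge v_4,\ v_5\wedge v_6),
\]
with no sums and no denominators. In particular, its vanishing expresses a single incidence in a straightedge construction on $n$ points of the projective plane. It also obeys Hadamard's inequality $|x|\leq\prod_p\|v_p\|^{\deg_{v_p}x}$.

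Our second result is the main tool in the proof. Write $[W]$ for the invariant of a web $W$. Call $W$ \emph{rigid} if, for every $k$, each $k$-sheeted cover of the graph $W$ evaluates to a scalar multiple of $[W]^k$.

\begin{theorem}[Sections~\ref{sec:walls}--\ref{sec:trees}]\label{thm:criterion}
For a connected basis web $W$ of $\cR_S$, the following are equivalent:
\begin{enumerate}
\item[(a)] $W$ is arborizable;
\item[(b)] $W$ is rigid;
\item[(c)] $W$ has no closed trajectory in the sense of Definition~\ref{def:traj}.
\end{enumerate}
\end{theorem}

Condition (c) is read off the planar web in linear time. Condition (b) is the one that can be verified for cluster monomials. To verify it, we extend the compatibility of the web basis with cuts to cuts along arbitrary basis webs, and then argue by induction on mutations. Theorem~\ref{thm:main} presupposes that cluster monomials are web invariants, which is \cite[Conj.\,9.3]{FP}. We do not assume this; it is established within the same induction.

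\medskip
Let us place these results among earlier ones. For Grassmannians, tree forms were known in the finite types $n\leq8$ \cite{FP}, and for $\Gr(3,9)$ by Fraser's use of a braid group action \cite{Fra}. These are the cases of finite mutation type. Lamberti \cite{Lam} studied the simplest non-arborizable webs, those with a single cycle. Conjecture~\ref{conj} has also served as a working hypothesis for scattering amplitudes \cite{RSV}.

Several of our tools are borrowed. The walls are a discrete form of the spectral networks of Gaiotto, Moore and Neitzke \cite{GMN}, drawn on the dual diskoid of \cite{FKK}. The state sum in Section~\ref{sec:states} is a loop series around a fixed point of belief propagation \cite{CC}, and the link between such fixed points and graph covers is familiar from \cite{Von}. The intersection number of two webs was introduced by Shen, Sun and Weng \cite{SSW}. The induction on mutations is modelled on \cite{Qin,KKOP}.

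\subsection{Outlook}

\paragraph{The converse.} We do not prove that every arborizable web is a cluster monomial. By Theorem~\ref{thm:criterion}, this is now the question of whether every web without closed trajectories can be reached by mutations.

\paragraph{Surfaces.} Walls and covers also make sense on a marked surface, where a similar conjecture is stated in \cite{FP14}. Only the disc is treated here.

\subsection{A list of notations}

\begin{center}
\small
\begin{tabular}{|l|l|l|}
\hline
Notation & Description & Definition\\
\hline
$[X]$ & Invariant of a diagram & Section~\ref{sec:diagrams}\\
$\cF_n$ & Ring of invariants of $n$ decorated flags & Section~\ref{sec:diagrams}\\
$\cF,\ \B$ & Its localization, and the localized web basis & Section~\ref{sec:cluster}\\
$\rho_i,\ \sigma_i,\ \ell_i$ & Directed edges around a face & Section~\ref{sec:walls}\\
$\pi_s(f),\ L(f)$ & Parents and term of a directed edge & Section~\ref{sec:cells}\\
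$I(W,Z),\ (W|Z)$ & Intersection number and degree pairing & Section~\ref{sec:I}\\
\hline
\end{tabular}
\end{center}

\section{Webs, trees and clusters}

This section fixes conventions and states the known results that we use. From now on $V=\C^3$, and $\wedge$ denotes both cross products, so that $\pr{u\wedge v}{w}=\det(u,v,w)$. We have
\begin{equation}\label{eq:cross}
(u\wedge v)\wedge\xi=\pr\xi u\,v-\pr\xi v\,u,\qquad
(v\wedge u)\wedge(v\wedge w)=\det(v,u,w)\,v,
\end{equation}
and the same with $V$ and $V^*$ exchanged.

\subsection{Diagrams and the web basis}\label{sec:diagrams}

Mark points $1,\dots,n$ anticlockwise on the boundary of a disc. A \emph{diagram} is an oriented graph drawn in the disc, possibly with crossings, whose vertices are trivalent sinks or sources and whose free ends lie at marked points. Edges with a free end are \emph{legs}; the others are \emph{inner}. The words connected, tree and cover refer to the abstract graph, in which different legs have different ends.

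Put $v_p$ on each leg leaving $p$ and $\xi_p$ on each leg entering $p$. Put a determinant, read anticlockwise, at each vertex. Contraction gives an element $[X]$ of
\[
\cF_n:=\C\big[\{(v_p,\xi_p)_{p=1}^n:\pr{\xi_p}{v_p}=0\}\big]^{\mathrm{SL}(V)}.
\]
Each $\cR_S$ is a subring of $\cF_n$.

A \emph{web} is a diagram without crossings. A face is \emph{closed} if it is a disc bounded by edges only. Its \emph{charge} counts $1$ for each corner at a vertex and $3$ for each corner at a marked point. A \emph{basis web} is a web whose closed faces all have charge at least $6$.

Every diagram reduces to basis webs by local relations. A crossing is the sum of its oriented smoothing and an $H$-shaped web. A loop gives a factor $3$, a digon a factor $-2$, and a square is the sum of its two resolutions. A closed face at a marked point gives $0$ if its charge is $3$ or $4$. If its charge is $5$, its inner edge can be erased, the two legs exchanging orientations.

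The invariants of basis webs form a basis of $\cF_n$, and those lying in $\cR_S$ form a basis of $\cR_S$. Two basis webs have the same invariant only if they agree up to isotopy and the order of parallel arcs \cite{Kup,FS,IOS}.

\subsection{Arborization and covers}

A \emph{term} is either a marked point or a formal unordered product $x\wedge y$ of two terms, called its \emph{branches}. In a diagram for $\cR_S$, each pendant rooted tree is described by a term.

Let $A,M,B$ be three distinct vertices forming a path, and suppose that $A$ and $B$ carry pendant trees with the same term $v$. The \emph{arborization step} of \cite[Sec.\,10]{FP} is the replacement
\begin{equation}\label{eq:step}
\begin{tikzpicture}[baseline=-2pt,scale=0.85,line width=0.7pt]
\draw (-1,0)--(3,0);
\draw (0,0)--(0,-0.6) node[below]{$v$};
\draw (2,0)--(2,-0.6) node[below]{$v$};
\draw (1,0)--(1,1.2);
\node[above] at (0,0){$A$};\node[below] at (1,0){$M$};\node[above] at (2,0){$B$};
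\node at (4.2,0){$\longmapsto$};
\draw (5.4,0)--(8.4,0);
\draw (6.9,0)--(6.9,-0.6) node[below]{$v$};
\draw (6.9,1.2)--(6.9,0.65) node[below]{$v$};
\end{tikzpicture}
\end{equation}
By \eqref{eq:cross} it preserves the invariant, for the appropriate cyclic order at the new vertex. A diagram is \emph{arborizable} if some sequence of such steps turns it into a forest.

A cover $\widetilde W$ of a web $W$ inherits orientations, cyclic orders and marked points, so $[\widetilde W]$ is defined. If a basis web is rigid, so is each of its components: take the trivial cover over the other components, and divide by their non-zero invariants.

\subsection{The cluster structure on flags}\label{sec:cluster}

Let $\cF$ be the localization of $\cF_n$ at the boundary arcs $\partial_p=\pr{\xi_{p+1}}{v_p}$ and $\bar\partial_p=\pr{\xi_p}{v_{p+1}}$. It has a basis $\B$, consisting of basis webs multiplied by Laurent monomials in these arcs.

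A triangulation of the $n$-gon defines a seed \cite{FG}. Its variables are the arcs $\pr{\xi_r}{v_p}$ along the sides and diagonals, in both orientations, and the tripods $\Delta_{pqr}=\det(v_p,v_q,v_r)$ of the triangles. The boundary arcs are frozen. The exchange relations for a triangle $pqr$, and for the diagonal $pr$ of a quadrilateral $pqrs$, are
\begin{align}
\Delta_{pqr}\det(\xi_p,\xi_q,\xi_r)&=\pr{\xi_q}{v_p}\pr{\xi_r}{v_q}\pr{\xi_p}{v_r}+\pr{\xi_p}{v_q}\pr{\xi_q}{v_r}\pr{\xi_r}{v_p},\label{eq:ex1}\\
\pr{\xi_r}{v_p}\,\Delta_{qrs}&=\pr{\xi_r}{v_q}\,\Delta_{prs}+\pr{\xi_r}{v_s}\,\Delta_{pqr}.\label{eq:ex2}
\end{align}
By \cite{IOS}, $\cF$ equals both the cluster algebra and the upper cluster algebra of this seed. Thus $\cF$ contains all cluster variables, and each of its elements is a Laurent polynomial in every seed.

\section{Walls and trajectories}\label{sec:walls}

In Sections~\ref{sec:walls}--\ref{sec:trees}, $W$ is a connected basis web of $\cR_S$ other than a single arc. Its \emph{outer} faces lie between consecutive legs, and its other faces are \emph{inner}. An outer face is closed when its two legs end at the same marked point. Every closed face has even charge, and we call it \emph{flat} if the charge is $6$. So a flat face is an inner hexagon, or a closed outer face with three vertices.

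Around a face we number the vertices $T_i$ anticlockwise, and let $e_i$ join $T_{i-1}$ to $T_i$. By a \emph{directed edge} $f$ we mean an edge with either of its two directions, regardless of the orientation of $W$; its reverse is $\bar f$. The directed edges entering $T_i$ are, in anticlockwise order,
\[
\rho_i\ \text{(from $T_{i-1}$)},\qquad \sigma_i\ \text{(not on the face)},\qquad \ell_{i+1}\ \text{(from $T_{i+1}$)}.
\]
For an inner edge $e$ on a face $z$, we regard the pair $(e,z)$ as an arrow leaving $z$ through $e$.

\begin{definition}\label{def:wall}
The \emph{walls} of $W$ form the smallest set of arrows with the following properties.
\begin{enumerate}
\item Every arrow leaving a face that is not flat is a wall.
\item If a wall enters an inner hexagon through $e_{i+3}$, or if walls enter it through both $e_{i+2}$ and $e_{i+4}$, then the arrow leaving it through $e_i$ is a wall.
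\end{enumerate}
\end{definition}

By minimality, no wall leaves a flat outer face, and the second rule is an equivalence.

\begin{definition}\label{def:traj}
A \emph{trajectory} is a non-backtracking path in $W$ such that, whenever three consecutive edges of the path run along one face, a wall enters that face through the middle edge. A \emph{closed trajectory} is a cyclic path with these properties.
\end{definition}

In particular, every \emph{zigzag}, turning left and right alternately, is a trajectory.

\begin{example}
Suppose that $W$ has exactly one inner face. Its boundary is a closed trajectory unless it borders a flat outer face. By Theorem~\ref{thm:criterion}, $W$ is therefore arborizable exactly when it does. For instance, the hexagon with legs at six different marked points is not arborizable.
\end{example}

The implication (a)$\Rightarrow$(b) of Theorem~\ref{thm:criterion} is immediate. The step \eqref{eq:step} modifies a tree-shaped piece of the diagram, so it lifts to $k$ disjoint steps in any $k$-sheeted cover, and all covers of a forest are trivial. We prove (b)$\Rightarrow$(c) in Section~\ref{sec:solution} and (c)$\Rightarrow$(a) in Section~\ref{sec:trees}.

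\section{Construction of a positive solution}\label{sec:solution}

We construct a configuration over $\R((t))$ whose incidences record the walls. Evaluating covers of $W$ at this configuration then detects closed trajectories.

\subsection{Frames at the vertices}

Let $e$ be an inner edge. List the edges entering its two ends anticlockwise as $(e,a,a')$ and $(\bar e,b,b')$. Then $a,b'$ lie on one face $z$ adjacent to $e$, and $a',b$ lie on the other face $z'$.

\begin{proposition}\label{prp:frames}
One can attach a vector over $\R((t))$ to each directed edge entering a sink, and a covector to each directed edge entering a source, so that the following hold.
\begin{enumerate}
\item At each vertex the three values, read anticlockwise, have determinant $1$. We call them the \emph{frame} of the vertex.
\item The matrix of pairings between the frames $(e,a,a')$ and $(\bar e,b,b')$ is
\begin{equation}\label{eq:gram}
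\begin{pmatrix}t^2\alpha&0&0\\0&t^{-1}\beta&t^2w(e,z)\\0&t^2w(e,z')&t^{-1}\gamma\end{pmatrix},
\end{equation}
where $\alpha,\beta,\gamma\in1+t\R[[t]]$ depend on $e$, and $w$ takes values in $\R[[t]]$.
\item Legs at the same marked point have proportional values.
\item $w(e,z)\neq0$ if and only if $(e,z)$ is a wall.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{The equations.} Take $\beta,\gamma,w$ as unknowns, and define $\alpha$ by requiring \eqref{eq:gram} to have determinant $1$. Set $w(e,z)=1$ when $z$ is not closed. In each closed outer face, replace the marked corner by three auxiliary vertices. The four sides at these vertices belong to this face alone; they get their own unknowns, with $w(e,z')=0$. Every closed face $z$ is now a polygon whose number of sides, say $2k$, is its charge.

A frame at one end of an edge and the matrix \eqref{eq:gram} determine the frame at the other end. So frames satisfying 1 and 2 exist once the holonomy around every polygon is trivial.

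To write this condition for $z$, rescale $\rho_i$ and $\ell_{i+1}$ by $t^{-1}$, and $\sigma_i$ by $t^2$; we use the same letters for the edges and their rescaled values. The diagonal entries of \eqref{eq:gram} become $\alpha,\beta,\gamma$, and the other two entries become
\begin{equation}\label{eq:rescaled}
\pr{\rho_{i-1}}{\ell_{i+1}}=w(e_i,z),\qquad \iota_i:=\pr{\sigma_{i-1}}{\sigma_i}=t^6\,w(e_i,z_i'),
\end{equation}
where $z_i'$ is the face across $e_i$. The equations are therefore regular at $t=0$.

\textbf{A solution at $t=0$.} Let $p_j$, $j\in\Z/k$, be the vectors $(\cos\frac{2\pi j}k,\sin\frac{2\pi j}k,1)$, scaled so that three consecutive ones have determinant $1$. Number the sinks evenly, and put
\[
\sigma_{2j}=p_j,\qquad \sigma_{2j+1}=p_j\wedge p_{j+1},\qquad \rho_i=\sigma_{i-2},\qquad \ell_{i+1}=\sigma_{i+2}.
\]
Then $\sigma_{i-1}\wedge\sigma_{i+1}=\sigma_i$, $\pr{\sigma_i}{\sigma_{i+1}}=0$ and $\pr{\sigma_i}{\sigma_{i+3}}=1$. This solves the equation for $z$ with $\alpha=\beta=\gamma=1$ and $w(e_i,z)=\det(p_0,p_1,p_3)$, which is zero for $k=3$ and positive for $k\geq4$.

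\textbf{Lifting.} Varying $w(e_i,z)$ moves the holonomy of $z$ in the direction of the rank one nilpotent $\sigma_{i-1}\otimes\sigma_i$, and at $t=0$ affects no other polygon. A matrix that is trace-orthogonal to all these nilpotents has every $p_j$ as an eigenvector. Hence they span $\mathfrak{sl}_3$ if $k\geq4$. If $k=3$, they span the off-diagonal matrices in the frame $(p_0,p_1,p_2)$, and the unknowns $\beta,\gamma$ of any one side supply the diagonal ones.

For an outer face choose this side to be auxiliary. For an inner face choose the first edge crossed by a shortest dual path to an outer face. With these choices the differential of the whole system is block triangular with surjective diagonal blocks. By Hensel's lemma the solution lifts to $\R[[t]]$.

\textbf{Properties 3 and 4.} Write $\ast$ for unspecified elements of $1+t\R[[t]]$. The block form of \eqref{eq:gram} gives $\rho_{i+1}=\ast\,\rho_i\wedge\sigma_i$ and $\ell_i=\ast\,\sigma_i\wedge\ell_{i+1}$. By \eqref{eq:cross},
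\begin{equation}\label{eq:twostep}
\rho_{i+2}=\ast\,\sigma_i-\ast\,\iota_{i+1}\,\rho_i,\qquad
\ell_{i-1}=\ast\,\sigma_i-\ast\,\iota_i\,\ell_{i+1}.
\end{equation}
In a closed outer face with auxiliary vertices $T_{-1},T_0,T_1$, the two legs $\ell_{-1}$ and $\rho_2$ are thus both proportional to $\sigma_0$. The legs at one marked point are consecutive, so this proves 3.

Now let $z$ be flat. Pair the expressions \eqref{eq:twostep} for $\rho_{i+5}$ and $\ell_{i+1}$. Since $\pr{\rho_{i+3}}{\sigma_{i+2}}=\pr{\sigma_{i+3}}{\ell_{i+3}}=0$, we obtain
\begin{equation}\label{eq:scatter}
w(e_i,z)=\ast\,\iota_{i+3}+\ast\,\iota_{i+2}\,\iota_{i+4}.
\end{equation}
This vanishes on the two inner edges of a flat outer face. For a face that is not flat, $w(e,z)$ has positive constant term.

Order $\R((t))$ by the sign of the lowest coefficient. By \eqref{eq:rescaled} and \eqref{eq:scatter}, a negative value of $w$ would force another one of smaller valuation. Hence $w\geq0$, and no cancellation occurs in \eqref{eq:scatter}. The support of $w$ therefore obeys the rules of Definition~\ref{def:wall}, so it contains every wall. Induction on the valuation shows that it contains nothing else.
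\end{proof}

\subsection{Rigid webs have no closed trajectories}\label{sec:states}

By property 3, the values of the legs determine, up to scalars, a configuration of the $v_p$ and $\xi_p$. We evaluate a $k$-sheeted cover $\widetilde W$ there. On each inner edge, expand the identity tensor in the frames at its two ends; the coefficients are the cofactors of \eqref{eq:gram}.

Only the following summands survive. A \emph{state} chooses a permutation of the three edges at each vertex, such that legs are fixed and each inner edge is either fixed at both ends or moved at both ends. We get
\[
[\widetilde W]=\zeta^k\sum_{\text{states }s}\mathrm{wt}(s),
\]
where $\zeta\neq0$ does not depend on the cover, and the identity state has weight $1$. A state moving $r$ edges has weight in $t^{3r}\R[[t]]$, and its moved edges form a subgraph without vertices of degree one.

A cycle supports exactly one state, with a transposition at each of its vertices. If the cycle runs through $a,e,b'$, along the face $z$, the cofactor at $e$ is a non-zero multiple of $w(e,z')$. If it zigzags through $e$, the cofactor is non-zero. By property 4, the weight is non-zero whenever the cycle projects to a closed trajectory.

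Suppose that $\Gamma$ is a closed trajectory. Let $N$ exceed both its length and the valuation of this weight $\mathrm{wt}(\Gamma)$. Free groups are residually finite, so $W$ has finite covers $W_1$ of arbitrarily large girth. Lift one period of $\Gamma$ to $W_1$, starting and ending at two lifts of the same directed edge, and exchange the heads of these two edges. This produces a cover $W_2$ of the same degree $k$.

If the girth is large enough, the $N$-neighbourhood of the lifted path in $W_1$ is a tree. The exchange turns it into a tree and a graph with one cycle, which projects to $\Gamma$. This is the only cycle of length at most $N$ in $W_2$. Hence
\[
[W_1]=\zeta^k\big(1+O(t^{N})\big),\qquad [W_2]=\zeta^k\big(1+\mathrm{wt}(\Gamma)+O(t^{N})\big).
\]
These series are distinct but have the same lowest term, so they cannot both be complex multiples of $[W]^k$. This proves (b)$\Rightarrow$(c).

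\section{The determination of the forest}\label{sec:trees}

Assume that $W$ has no closed trajectory. Since $W$ is finite, it then has no infinite trajectory either. We first attach a term to each directed edge, and then use these terms to drive the arborization.

\subsection{Cells and their parents}\label{sec:cells}

A \emph{turn} is a non-backtracking path $(e,f)$; its \emph{sense} is left or right. If $e$ is inner, the turn extends to a unique zigzag $(a,e,f)$. Let $z$ be the face in the corner between $a$ and $e$. We call $(a,e,f)$ a \emph{shortcut} for the turn $(e,f)$ if $(e,z)$ is not a wall. Two remarks follow from the definitions.
\begin{itemize}
\item If $e$ is inner and $(e,f)$ has no shortcut, both backward extensions of $(e,f)$ are trajectories.
\item Let $a'$ and $d$ be the remaining edges entering the tail and the head of $e$. If $(a,e,f)$ is a shortcut, so is its \emph{partner} $(d,\bar e,\bar a')$.
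\end{itemize}

A \emph{cell} is a class of directed edges under the equivalence generated by $a\sim f$ for shortcuts $(a,e,f)$. For each sense $s$ we define $\pi_s(f)$ and $\nu_s(f)$ as follows. If $f$ is a leg directed away from the marked point $p$, put $\pi_s(f)=p$ and $\nu_s(f)=0$. Otherwise let $(e,f)$ be the turn of sense $s$. If it has no shortcut, let $\pi_s(f)$ be the cell of $e$, and $\nu_s(f)=0$. If it has a shortcut $(a,e,f)$, put $\pi_s(f)=\pi_s(a)$ and $\nu_s(f)=\nu_s(a)+1$. The recursion follows a zigzag backwards, so it terminates.

\begin{lemma}\label{lem:cells}
For every shortcut $(b,d,f)$ and both senses $s$, we have $\pi_s(b)=\pi_s(f)$ and $\nu_s(b)\leq\nu_s(f)$.
\end{lemma}

\begin{proof}
This holds by definition if $s$ is the sense of $(d,f)$. For the other sense we use induction on $\nu_s(f)$. The face between $b$ and $d$ is flat. Up to reflection we may assume $b=\rho_5$, $d=\rho_0$ and $f=\bar\sigma_0$. The turns of sense $s$ into $f$ and $b$ are then $(\ell_1,f)$ and, if $b$ is inner, $(\rho_4,b)$.

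Suppose that the face is outer. Its legs are either $b$ and $\ell_2$, or $\rho_4$ and $\ell_1$. In the first case $(\ell_2,\ell_1,f)$ is a shortcut, so $\pi_s(b)$ and $\pi_s(f)$ both equal the marked point. This also shows that the two legs of a flat outer face lie in one cell, which settles the second case.

Suppose that the face is an inner hexagon. No wall leaves through $e_0$. So none enters through $e_3$, and a wall leaves through $e_1$ exactly when one enters through $e_4$.

If no wall enters through $e_4$, then $(\ell_2,\ell_1,f)$ and $(\sigma_3,\rho_4,b)$ are shortcuts. The induction hypothesis for the shortcut $(\sigma_3,\ell_3,\ell_2)$ gives the claim.

If a wall enters through $e_4$, then $\pi_s(f)$ and $\pi_s(b)$ are the cells of $\ell_1$ and $\rho_4$. In this case no wall enters through $e_2$. Hence $(\sigma_2,\ell_2,\ell_1)$ and $(\sigma_2,\rho_3,\rho_4)$ are shortcuts, and the two cells coincide.
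\end{proof}

Thus $\pi_{\mathrm{left}}$ and $\pi_{\mathrm{right}}$ are constant on each cell. If the cell contains a leg directed away from $p$, both equal $p$. Otherwise both are cells, which we call its \emph{parents}.

\begin{lemma}\label{lem:parents}
There is no infinite sequence of cells in which each cell is a parent of the preceding one.
\end{lemma}

\begin{proof}
From any edge of a cell $C$, the backward zigzag starting with sense $s$ reaches an edge $e\in\pi_s(C)$ through a turn without shortcut. Both backward extensions of that turn are trajectories, so we may continue from $e$ with either sense. An infinite sequence of parents would thus give an infinite trajectory.
\end{proof}

We can therefore define a term recursively by $L(C)=p$ or $L(C)=L(\pi_{\mathrm{left}}C)\wedge L(\pi_{\mathrm{right}}C)$, according to the two cases above. Write $L(f)$ for the term of the cell of $f$.

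\subsection{Local surgery}

We allow pendant trees to be declared \emph{leaves}, each regarded as a single leg carrying its term. Vertices and inner edges now mean those outside the leaves. A directed edge is \emph{active} unless it points into a leaf. We maintain a term $L(f)$ on each active edge, and a set of paths $(a,e,f)$ of active edges, still called shortcuts, at most one for each turn $(e,f)$. They satisfy the following conditions.
\begin{enumerate}
\item[(i)] The edge leaving a leaf carries the term of that leaf. In each turn of active edges, one of the two terms is a branch of the other.
\item[(ii)] A shortcut $(a,e,f)$ has $L(a)=L(f)$. Its partner is a shortcut whenever the last edge of the partner is active.
\item[(iii)] There is a height function $h$ on active edges, finite on inner edges and $-\infty$ on legs. It satisfies $h(f)>h(a)$ for each shortcut $(a,e,f)$, and $h(f)>h(e)$ for each turn $(e,f)$ without shortcut.
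\end{enumerate}

These hold for $W$ with its legs as leaves. Condition (i) is clear for a turn without shortcut. A shortcut $(a,e,f)$ reduces it to the previous turn $(a,e)$ of the zigzag. For (iii), order inner edges by the size of $L(f)$ and then by $\nu_{\mathrm{left}}(f)+\nu_{\mathrm{right}}(f)$, and use Lemma~\ref{lem:cells}.

We show that, as long as an inner edge remains, one of three moves reduces the number of vertices. Components that become trees are set aside. We may discard any case in which two equal pendant trees meet at a vertex, or a term is paired with one of its branches, because $[W]\neq0$.

\paragraph{Move 1.} Suppose that a vertex has two leaves $e,d$ and an outgoing inner edge $f$. By (i) there are three cases, up to symmetry. If $L(e)$ and $L(d)$ are branches of $L(f)$, then $L(f)=L(e)\wedge L(d)$. If $L(f)$ is a branch of both, apply \eqref{eq:step} with $v=L(f)$. If $L(d)$ is a branch of $L(f)$, which is a branch of $L(e)$, apply \eqref{eq:step} with $v=L(d)$. In each case the tree hanging at $f$ now has term $L(f)$. Declare it a leaf, and forget the shortcuts that have become meaningless. Conditions (i)--(iii) are inherited.

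\medskip
If Move 1 does not apply, choose a directed inner edge $f$ of minimal height, with turns $(e,f)$ and $(d,f)$. By (iii), each of these turns either starts at a leaf or has a shortcut starting at a leaf. They do not both start at leaves, so one of the next two moves applies.

\paragraph{Move 2.} Suppose that $(a,e,f)$ is a shortcut and that $a,d$ come from leaves. Let $a'$ be the other edge entering the tail of $e$. It is inner, and $L(\bar a')=L(d)$ by (ii). One of the terms $L(a)=L(f)$ and $L(d)$ is a branch of the other. Apply \eqref{eq:step}, with $v$ the smaller of the two. The effect is to erase $e$ and its two ends, and to attach a leaf $L(a)$ at the tail of $f$ and a leaf $L(d)$ at the tail of $\bar a'$. Again (i)--(iii) are inherited.

\paragraph{Move 3.} Suppose that $(a,e,f)$ and $(b,d,f)$ are shortcuts and that $a,b$ come from leaves, both with term $v=L(f)$. Let $a'$ and $b'$ be the other edges entering the tails of $e$ and $d$. They are inner, so the partners $(d,\bar e,\bar a')$ and $(e,\bar d,\bar b')$ are shortcuts. Hence
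\[
L(\bar b')=L(e),\quad h(\bar b')>h(e),\qquad L(\bar a')=L(d),\quad h(\bar a')>h(d).
\]
In particular $\bar a'\neq d$, so the tails of $e$ and $d$ are distinct. Apply \eqref{eq:step}. Now $f$ comes from a leaf $v$, while $a',b'$ and another leaf $v$ enter a new vertex.

Let $\bar b'$ take over the height of $e$ and the shortcuts ending in $e$. Let $\bar a'$ likewise take over from $d$. Heights have only decreased, so it remains to treat the turns $(\bar b',g)$, and symmetrically the turns $(\bar a',g)$.
\begin{itemize}
\item If $(\bar b',g)$ had no shortcut, or had the shortcut from the leaf $b$, we keep this status. In the second case the partner ended in $d$ and now ends in $\bar a'$, as required.
\item If it had the shortcut from $\bar d$, and $(a',e,\bar d)$ was a shortcut, we declare $(a',\bar b',g)$ a shortcut. Then $L(g)=L(a')$ and $h(g)>h(\bar d)>h(a')$. The partner ends in an inactive edge.
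\item Otherwise it had the shortcut from $\bar d$, and $(e,\bar d)$ had none. Indeed, the partner of $(a,e,\bar d)$ would have been a second shortcut for $(\bar e,\bar a')$. We declare no shortcut, and $h(g)>h(\bar d)>h(e)$ gives (iii).
\end{itemize}

The process ends with a forest. This proves (c)$\Rightarrow$(a) and completes the proof of Theorem~\ref{thm:criterion}.

\section{Rigidity of cluster monomials}\label{sec:rigidity}

We show that the cluster monomials of $\cF$ are rigid basis webs, and then pass to $\cR_S$. In this section we identify basis webs with their invariants.

\subsection{Intersection numbers}\label{sec:I}

Let $Z^+$ be the web $Z$ rotated anticlockwise by half a step, so that the marked point $p$ moves to a point $p^+$ between $p$ and $p+1$. Let $X$ be a diagram transverse to $Z^+$. A point of $X\cap Z^+$ \emph{costs} $2$ if the tangent vectors of $X$ and $Z^+$ form a positive basis there, and $1$ otherwise. For basis webs $W,Z$, let $I(W,Z)$ be the least total cost over all basis webs representing them. Up to normalization this is the pairing of \cite{SSW}.

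\begin{lemma}\label{lem:reduction}
Let $Z$ be a basis web and $X$ a diagram. Each basis web occurring in $[X]$ can be drawn with cost at most that of $X$. If $Z$ consists of arcs, the same holds for the number of intersection points.
\end{lemma}

\begin{proof}
Crossings of $X$ are resolved away from $Z^+$. It then suffices to show that a closed face $Q$ of charge at most $5$ can be made disjoint from $Z^+$ without raising the cost, since the relation for $Q$ can afterwards be applied away from $Z^+$.

Suppose that $Z^+$ meets $Q$, cutting it into regions $F$. Let $F$ have $n_F$ corners at vertices of $Z^+$, and meet $\partial Q$ in $r_F$ intervals. Euler's formula gives $\sum_F(6-n_F-3r_F)=6$. Since $Z$ is a basis web,
\begin{equation}\label{eq:euler}
\sum_{r_F=1}(3-n_F)\geq6.
\end{equation}
So for some $F$ with $r_F=1$, the number $3-n_F$ exceeds the charge of the corners of $Q$ lying in $F$. Then $F$ is a bigon between $X$ and $Z^+$, with no marked point and at most two vertices on its boundary.

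Push $X$ across $F$. If there is no vertex, two intersections disappear. If there is one, two intersections of equal sign become one of the opposite sign, so the cost changes from $4$ to $1$ or from $2$ to $2$. If there are two, a pair of intersections of opposite signs is replaced by another such pair. (When each web contributes one vertex, we move the vertex of $X$ past that of $Z^+$ into an adjacent region.) Each move lowers the number of edges of $Z^+\cap Q$, so the process terminates.
\end{proof}

\begin{lemma}\label{lem:frozen}
We have $I(\partial_p,Z)=2\deg_{v_p}Z+\deg_{\xi_p}Z$ and $I(\bar\partial_p,Z)=\deg_{v_p}Z+2\deg_{\xi_p}Z$.
\end{lemma}

\begin{proof}
These are the costs of the arc drawn along the boundary, with a small half circle around $p^+$. For any other position, apply \eqref{eq:euler} to the region between the arc and this half circle. Bigons with at most two vertices along the arc are removed as before. There are none along the half circle, because $Z$ is a basis web. So, unless the region misses $Z^+$, its two ends each contribute $3$ to \eqref{eq:euler}. Then an edge of $Z^+$ runs directly from the half circle to the arc, and costs the same at both. Discard it and repeat.
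\end{proof}

Let $\tau$ be the automorphism $v_p\mapsto\xi_{p+1}$, $\xi_p\mapsto v_{p+1}$. It permutes the basis webs, and the definition of the cost gives
\begin{equation}\label{eq:tau}
I(Z,W)=I(\tau W,Z).
\end{equation}
By Lemma~\ref{lem:reduction} and \eqref{eq:tau}, if $W$ occurs in the product $W_1W_2$, then
\begin{equation}\label{eq:sub}
I(W,Z)\leq I(W_1,Z)+I(W_2,Z),\qquad I(Z,W)\leq I(Z,W_1)+I(Z,W_2).
\end{equation}
Equality holds when $W_1$ is a boundary arc, since $W$ is then a disjoint union. By Lemma~\ref{lem:frozen}, boundary arcs contribute linearly in the degree of the other argument. Hence $I$ extends to $\B\times\B$, additively in boundary arcs, and \eqref{eq:tau} and \eqref{eq:sub} remain valid. For $0\neq f\in\cF$, let $I(f,Z)$ and $I(Z,f)$ be the maxima over the basis elements occurring in $f$.

Put $d_p=(\deg_{v_p},\deg_{\xi_p})$, and define
\[
(W|Z):=\sum_p d_p(W)\begin{pmatrix}2&1\\1&2\end{pmatrix}d_p(Z)^{\mathsf T},\qquad
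W^\vee:=\tau W\cdot\prod_p\partial_p^{-\deg_{v_p}W}\,\bar\partial_p^{-\deg_{\xi_p}W}.
\]
Then $W^\vee\in\B$, and
\begin{equation}\label{eq:dual}
I(W^\vee,Z)=I(Z,W)-(W|Z).
\end{equation}

\subsection{Adapted seeds}

Consider a seed of $\cF$ with variables $(x_j)_{j\in J}$, frozen ones included. Let $(\epsilon_j)$ be the standard basis of $\Z^J$, and $b_k\in\Z^J$ the column of the exchange matrix at a mutable index $k$. The monomial $x^{b_k}$ has degree zero.

\begin{definition}
The seed is \emph{adapted} if there are a bijection $\Z^J\to\B$, $g\mapsto W_g$, and a non-degenerate bilinear form $\Pi$ on $\Z^J$, such that for all $g,h\in\Z^J$ and $a\in\N^J$:
\begin{enumerate}
\item[(A1)] $W_a=x^a$ and $I(W_g,x^a)=\Pi(g,a)$;
\item[(A2)] $x^g$ has coefficient $1$ in the Laurent expansion of $W_g$;
\item[(A3)] $\Pi(g,h)+\Pi(h,g)=(x^g|x^h)$, and $\Pi(b_k,\epsilon_j)=\pm3\delta_{jk}$.
\end{enumerate}
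\end{definition}

The seed of a triangulation is adapted; this is proved in Appendix~\ref{app}. Condition (A1) alone implies that
\begin{equation}\label{eq:bound}
\Pi(m,a)\leq\Pi(g,a)\qquad\text{for every exponent $m$ of $W_g$ and every }a\in\N^J.
\end{equation}
Indeed, for large $c$ the basis element $x^{c+m}$ occurs in $x^cW_g$, and \eqref{eq:sub} applies.

\begin{lemma}\label{lem:valuation}
In an adapted seed, $W_{g+h}$ occurs in $W_gW_h$. For $0\neq f\in\cF$ and $a\in\N^J$,
\[
I(f,x^a)=\max_m\Pi(m,a),\qquad I(x^a,f)=\max_m\Pi(a,m),
\]
where $m$ runs over the exponents of the Laurent expansion of $f$.
\end{lemma}

\begin{proof}
Order $\Z^J$ lexicographically, first by $\Pi(\cdot,a)$ and then by the $\Pi(\cdot,\epsilon_j)$. By (A2) and \eqref{eq:bound}, the leading term of $W_g$ is $x^g$. This gives the first claim and the first formula. In particular $I(\cdot,x^a)$ turns products into sums, and by \eqref{eq:tau} so does $I(x^a,\cdot)$. The second formula holds for polynomials in the $x_j$ by (A1), and follows in general on clearing denominators.
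\end{proof}

\begin{proposition}\label{prp:mutation}
A mutation of an adapted seed is adapted.
\end{proposition}

\begin{proof}
Mutate at $k$, and choose $b=\pm b_k$ with $\Pi(b,\epsilon_k)=-3$, so that $\Pi(\epsilon_k,b)=3$. Put $\epsilon_k'=-\epsilon_k+[-b]_+$, where $[\cdot]_+$ is the positive part. We describe the new seed in the same lattice, with $\epsilon_k'$ replacing the basis vector $\epsilon_k$. Its Laurent monomials are then
\[
y^g=x^g(1+x^b)^{-g_k}.
\]
We keep the form $\Pi$. Condition (A3) persists, as compatible pairs are stable under mutation \cite[Sec.\,3]{BZ}.

\textbf{The new monomials.} Let $u=r\epsilon_k'+a$, with $r\in\N$, $a\in\N^J$ and $a_k=0$. Then $y^u=x^u(1+x^b)^r$ lies in $\cF$. Let $W\in\B$ occur in $y^u$, and let $m$ be an exponent of $W$. Lemma~\ref{lem:valuation} gives
\[
\Pi(m-u,\epsilon_j)\leq0,\qquad \Pi(\epsilon_j,m-u)\leq3r\delta_{jk}.
\]
The left-hand sides are opposite, because $x^{m-u}$ has degree zero. So $m$ lies on the segment from $u$ to $u+rb$. As $W$ is also Laurent in the new seed, it is divisible by $(1+x^b)^r$, and hence proportional to $y^u$. Comparing leading terms gives $y^u=W_u$.

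\textbf{Intersection numbers.} The function $\phi(g)=I(W_g,y^u)$ vanishes at $0$, and is subadditive by \eqref{eq:sub} and Lemma~\ref{lem:valuation}. Let $c\in\N^J$. By \eqref{eq:dual} and (A3) we have $I((x^c)^\vee,x_j)=-\Pi(c,\epsilon_j)$, so $(x^c)^\vee=W_{-c}$. Therefore
\[
\phi(c)=\Pi(c,u)+3rc_k,\qquad \phi(-c)=I(y^u,x^c)-(x^c|y^u)=-\Pi(c,u).
\]
For $j\neq k$ this gives $\phi(\epsilon_j)+\phi(-\epsilon_j)=0$, and subadditivity forces $\phi(g+\epsilon_j)=\phi(g)+\phi(\epsilon_j)$. Since $\Pi(b,u)=3r$, we conclude that
\[
\phi(g)=\Pi(g,u)+3r[g_k]_+=\Pi(g+[g_k]_+b,\,u).
\]
So (A1) holds in the new seed if $W_g$ receives the new index $g+[g_k]_+b$. This reindexing is a bijection, and it fixes every $u$ as above.

\textbf{Coefficients.} By (A2) and \eqref{eq:bound}, the terms of $W_g$ with exponents in $g+\Z b$ add up to $x^gP(x^b)$, for a polynomial $P$ with $P(0)=1$. In the new seed, the terms with exponents in this coset add up to $y^gP(y^b)(1+y^b)^{g_k}$. The factor after $y^g$ is a polynomial in $y^b$. Its degree is at most $[g_k]_+$, by \eqref{eq:bound} in the new seed and $\Pi(b,\epsilon_k')=3$. It therefore equals $(1+y^b)^{[g_k]_+}$, which proves (A2).
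\end{proof}

\begin{proposition}\label{prp:rigid}
Every cluster monomial of $\cF$ that lies in $\cF_n$ is a rigid basis web.
\end{proposition}

\begin{proof}
All seeds are adapted, so such a monomial $x^a$ is a basis web $W$. A $k$-sheeted cover $\widetilde W$ can be drawn close to any drawing of $W$, at $k$ times the cost. By Lemma~\ref{lem:reduction} and \eqref{eq:tau},
\[
I([\widetilde W],x_j)\leq k\,\Pi(a,\epsilon_j),\qquad I(x_j,[\widetilde W])\leq k\,\Pi(\epsilon_j,a).
\]
Let $m$ be an exponent of $[\widetilde W]$. By Lemma~\ref{lem:valuation}, the opposite numbers $\Pi(m-ka,\epsilon_j)$ and $\Pi(\epsilon_j,m-ka)$ are both non-positive. They vanish for all $j$, so $m=ka$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:final}

\paragraph{Grassmannians.} We first record a way to recognize exchange relations in $\cF$. Suppose that $x_k$ is mutable and $x_ky=M_1+M_2$, where $y\in\cF$ and $M_1\neq M_2$ are coprime squarefree monomials in the other variables of the seed. Since $y$ is Laurent in the mutated seed, the exchange binomial divides $M_1+M_2$ in the Laurent ring. The latter is irreducible there. So the two binomials are equal, and $y$ is the mutation of $x_k$.

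Start with the triangulation whose diagonals all end at $1$. Apply this observation to the identity \eqref{eq:ex2} with $(p,q,r,s)=(1,k-1,k,k+1)$, for $k=3,\dots,n-1$. This replaces $\pr{\xi_k}{v_1}$ by $\Delta_{k-1,k,k+1}$. Then apply it with $(p,q,r,s)=(k,k+1,1,2)$, for $k=3,\dots,n-1$ in this order. This replaces $\pr{\xi_1}{v_k}$ by $\Delta_{1,2,k+1}$.

The mutable variables are now the $\Delta_{1,k,k+1}$, $\Delta_{1,2,k}$ and $\Delta_{k-1,k,k+1}$. They form the standard extended Pl\"ucker cluster of $\Gr(3,n)$ \cite{Sco}, whose quiver has no multiple arrows and has connected mutable part. By the same observation, each of its exchange relations is one of $\cF$. The corresponding columns of the two exchange matrices thus agree up to a common sign. Hence every cluster monomial of $\Gr(3,n)$ is one of $\cF$, and by Proposition~\ref{prp:rigid} it is a rigid basis web.

\paragraph{General sign strings.} Replace each covector by the cross product of two new adjacent vectors. By the functoriality theorem of \cite[Sec.\,8]{FP}, each such substitution embeds the ring as a cluster subalgebra. We obtain an embedding $\varphi$ of $\cR_S$ into the coordinate ring of a Grassmannian, which takes cluster monomials to cluster monomials.

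On a basis web $W$, the map $\varphi$ attaches a new vertex to each covector leg. Resolve the resulting crossings row by row. Every smoothing vanishes, and a triangular honeycomb remains at each former covector. The faces between its legs keep their charge, and the new closed faces are flat. So $\varphi(W)$ is a basis web $W'$.

As $\varphi$ is injective, every cluster monomial of $\cR_S$ is therefore a basis web $W$ with $W'$ rigid. A cover $\widetilde W$ of $W$ extends to a cover $\widetilde W'$ of $W'$ that is trivial over the honeycombs, and $[\widetilde W']=\varphi([\widetilde W])$. Hence $W$ is rigid.

\paragraph{Conclusion.} Each component of $W$ is rigid, and so is arborizable by Theorem~\ref{thm:criterion}. Finally, cluster variables are irreducible \cite{GLS}, and each component of a forest has positive degree. The forest of a cluster variable is therefore a single tree.\qed

\appendix
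\section{The seed of a triangulation}\label{app}

We show that the seed $(x_j)$ of a triangulation is adapted. The resulting parametrization of basis webs is essentially that of \cite{DS,FS,SSW}. We include a proof because the coefficient in (A2) is needed.

\paragraph{Cutting into triangles.} Rotate the triangulation by half a step and draw it with straight chords, so that each side cuts off one marked point. Filter $\cF_n$ by the number of points in which a diagram meets the rotated diagonals. By Lemma~\ref{lem:reduction}, the basis webs give a basis of $\operatorname{gr}\cF_n$.

Regard each rotated triangle as a disc with one marked point on each side. In the tensor product of the corresponding copies of $\cF_3$, let $\mathcal P$ be the subalgebra where the numbers of strands in each direction match along every diagonal. Joining the strands defines a surjective homomorphism $\mathcal P\to\operatorname{gr}\cF_n$. It is well defined, because the complement of the top component of $V^{\otimes a}\otimes V^{*\otimes b}$ is spanned by images of tensor products with fewer factors. Decomposing tensor products along the diagonals shows that both sides have the same dimension in each degree. So the map is an isomorphism.

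The basis webs of $\cF_3$ are the monomials in the six arcs and the two tripods that do not contain both tripods \cite{Kup,IY}. Let $\mathsf M$ be the resulting monomial basis of $\mathcal P$. Cut a basis web drawn with the fewest intersections. Its pieces are non-zero and have no inner face of charge below $6$. They reduce to basis webs by the relation for charge $5$ alone, whose coefficient is $1$. Hence the isomorphism matches $\mathsf M$ with the basis webs, say $m\mapsto W_m$.

\paragraph{Costs.} Draw $m\in\mathsf M$ by superposing corner arcs and tripods in each triangle, and let $c_j(m)$ be the cost of this \emph{standard diagram} against $x_j^+$. Against the tripod $x_j^+$ of a triangle, each tripod in that triangle is drawn with cost $3$, and the two monomials on the right of \eqref{eq:ex1} cost $6$ and $3$.

Make $\mathsf M$ a commutative monoid, written additively, by replacing each product of two opposite tripods with the monomial of cost $6$. The $c_j$ are additive. They separate the elements of $\mathsf M$: in one triangle, the costs on the sides determine a monomial up to exchanging the three monomials in \eqref{eq:ex1}. Moreover, $W_{m+m'}$ has coefficient $1$ in $W_mW_{m'}$.

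Lemma~\ref{lem:reduction} gives $I(W_m,x_j)\leq c_j(m)$. By Lemma~\ref{lem:frozen}, equality holds for the powers of the product $W_\omega$ of all boundary arcs. Here $\omega$ is the product of all corner arcs. So for each $m$ there is $m'$ with $m+m'\in\N\omega$, and \eqref{eq:sub} forces $I(W_m,x_j)=c_j(m)$. It also follows that $\B$ is indexed by the group generated by $\mathsf M$.

\paragraph{The three conditions.} Define $\epsilon_j$ by $W_{\epsilon_j}=x_j$. A power of a tripod is a honeycomb, so $x^a$ is a basis web, necessarily $W_{\sum a_j\epsilon_j}$. For large $c$, the product $x^cW_g$ is a polynomial in the $x_j$ that contains $W_{c+g}$ with coefficient $1$. So the $\epsilon_j$ form a basis of the indexing group, and (A2) holds.

Put $\Pi(g,\epsilon_j)=c_j(g)$; this form is non-degenerate. By \eqref{eq:sub}, we have $I(W_{\pm g},x^a)\leq\pm\Pi(g,a)$ and $I(W_g,x^a)+I(W_{-g},x^a)\geq0$. This proves (A1).

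Finally, draw $x_i$ alongside $x_i^+$, with each leg turning back from $p^+$ to $p$. This is a standard diagram, so it computes $\Pi$:
\[
\Pi(\epsilon_i,\epsilon_j)=\kappa_{ij}+\sum_p\lambda_p.
\]
Here $\kappa_{ij}$ is $2$ for equal arcs, $1$ for opposite arcs, $3$ for equal tripods, and $0$ otherwise. The sum runs over the common marked points $p$ at which the leg of $x_i$ is strictly nearer to the side $[p,p+1]$ than the leg of $x_j$. We have $\lambda_p=2$ if these legs are equally oriented, and $\lambda_p=1$ if not.

The first half of (A3) is immediate from this formula. For the second, apply it to the ratio of the two monomials on the right of \eqref{eq:ex1} or \eqref{eq:ex2}. The result is $\pm3$ against the exchanged variable and $0$ against all others. This is the compatibility condition for the quantum seed of \cite{IY}.

\end{document}
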